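# Gaining the logarithm in the dichromatic number of oriented graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős and Neumann-Lara conjectured that oriented graphs of maximum degree $\Delta$ have dichromatic number $O(\Delta/\log\Delta)$. The best known general bounds are linear in $\Delta$. We prove the bound $O(\Delta\log\log\Delta/\log\Delta)$, even when $\Delta$ is only the maximum out-degree. We obtain the conjectured order itself for the fractional dichromatic number, and for the dichromatic number of graphs with at most $\exp(\Delta^{1-\varepsilon})$ vertices. We also show that every oriented graph with $n$ vertices and average degree $d$ has an acyclic set of size $(\frac16-o(1))\,n\log_2 d/d$. This proves a conjecture of Aharoni, Berger and Kfir up to a constant factor.

## 1. Introduction

An *oriented graph* is a finite digraph without loops, parallel arcs or directed 2-cycles. Degrees, neighbourhoods and distances refer to the underlying graph unless stated otherwise. A vertex set is *acyclic* if it induces no directed cycle. The *dichromatic number* $\vec\chi(D)$ is the least number of acyclic sets covering $V(D)$. The *fractional dichromatic number* $\vec\chi_f(D)$ is the least $t$ such that some random acyclic set contains each vertex with probability at least $1/t$.

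Write $\Delta$ for the maximum degree, and put
$$\tilde\Delta=\max_v\sqrt{d^+(v)d^-(v)},\qquad \Delta_{\min}=\max_v\min\{d^+(v),d^-(v)\}.$$
Thus $\Delta_{\min}\le\tilde\Delta\le\Delta/2$, and $\Delta_{\min}$ is at most the maximum out-degree. Logarithms are natural unless a base is shown.

### Previous work

Erdős and Neumann-Lara [4] conjectured that oriented graphs satisfy $\vec\chi=O(\Delta/\log\Delta)$. McDiarmid and Mohar conjectured the same with $\tilde\Delta$ in place of $\Delta$ (see [7]). Progress on the general bound has been as follows.

| Authors | Upper bound on $\vec\chi$ |
|---|---|
| Harutyunyan and Mohar [7] | $(1-e^{-13})\tilde\Delta$ for large $\tilde\Delta$ |
| Golowich [6] | $\frac25\Delta+O(1)$ and $\sqrt{2/3}\,\tilde\Delta+O(1)$ |
| Kawarabayashi and Picasarri-Arrieta [8] | $\frac13\Delta+2$ and $\frac{\sqrt2}2\tilde\Delta+2$ |

To my knowledge, no general $o(\Delta)$ bound was known. Even the conjecture $\vec\chi\le\lceil\tilde\Delta/2\rceil+1$ of Harutyunyan and Mohar [7] is listed as open in [8]. The recent logarithmic bounds for $K_r$-free graphs (see [3] and its references) do not apply, since an oriented graph can contain a tournament on $\Delta+1$ vertices.

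For a single acyclic set, Aharoni, Berger and Kfir [1] conjectured a lower bound of order $n\log d/d$, with a specific constant, where $d$ is the average degree.

### New results

**Theorem 1.** Every oriented graph with $n$ vertices and average degree at most $d$ has an acyclic set of size at least
$$\Big(\frac16-o(1)\Big)\frac{n\log_2 d}{d}\qquad(d\to\infty).$$

**Theorem 2.** Let $D$ be an oriented graph with $n$ vertices and maximum degree at most $\Delta$, where $\Delta\ge2$.

(a) $\vec\chi_f(D)=O(\Delta/\log\Delta)$.

(b) For every $\varepsilon\in(0,1)$ there is a set $X$ of at most $n\exp(-\Delta^{1-\varepsilon})$ vertices with $\vec\chi(D-X)=O_\varepsilon(\Delta/\log\Delta)$. Consequently
$$\vec\chi(D)=O_\varepsilon\Big(\frac{\Delta}{\log\Delta}\Big(1+\frac{\log n}{\Delta^{1-\varepsilon}}\Big)\Big).$$

**Theorem 3.** Every oriented graph $D$ with $\Delta_{\min}\ge3$ satisfies
$$\vec\chi(D)=O\Big(\frac{\Delta_{\min}\log\log\Delta_{\min}}{\log\Delta_{\min}}\Big).$$

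Theorem 1 and the bounds $O(\Delta/\log\Delta)$ in Theorem 2 are tight up to constants. Indeed, a typical tournament on $d+1$ vertices has no acyclic set larger than $(2+o(1))\log_2d$, and we can take disjoint copies of it.

Theorem 3 proves the Harutyunyan–Mohar conjecture for all large $\tilde\Delta$. It proves the Erdős–Neumann-Lara and McDiarmid–Mohar conjectures up to a $\log\log$ factor. I have not removed that factor in general.

### The idea

Give labels to a random set of vertices, and penalise arcs whose ends have the same label. Now split each label at random into two ordered labels. A quarter of the penalised arcs become increasing and no longer need a penalty. The penalty on the others can therefore be multiplied by $4/3$ at no cost.

A variance identity then lets us forbid the decreasing arcs altogether, in exchange for lowering the penalty on equal labels by $\log 2$. The map $\beta\mapsto\frac43\beta-\log2$ drives every $\beta>\log 8$ to infinity. So a model with a constant penalty, which is easy to analyse, turns into one supported on acyclic sets.

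This proves Theorems 1 and 2 (Sections 2–4). Theorem 3 uses the Local Lemma, so it needs a local version of the construction (Sections 5 and 6). That is where the $\log\log$ factor is lost.

We use Chernoff's, McDiarmid's and Pinsker's inequalities, the symmetric Local Lemma, linear programming duality and Brouwer's fixed point theorem in their standard forms.

## 2. Label models

Let $D$ be an oriented graph on a set $V$ of $n$ vertices. For $S\subseteq V$, let $e(S)$ be the number of arcs inside $S$. A *model* on $D$ consists of:

- a finite set of *labels*;
- *activities* $\lambda_v^i\ge0$, for each vertex $v$ and label $i$, with $\sum_i\lambda_v^i\le1$;
- *weights* $w_{ij}\in[0,1]$, for each ordered pair of labels.

A *configuration* $\sigma$ either leaves a vertex $v$ *empty*, written $\sigma_v=\ast$, or gives it a label $\sigma_v=i$ with $\lambda^i_v>0$. Put
$$\pi(\sigma)=\prod_{v:\,\sigma_v\ne\ast}\lambda_v^{\sigma_v}\prod_{\substack{u\to v\\ \sigma_u,\sigma_v\neq\ast}}w_{\sigma_u\sigma_v},\qquad Z=\sum_\sigma\pi(\sigma).$$
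The *Gibbs measure* is $\pi/Z$. Let $N_i$ be the number of vertices with label $i$, let $N=\sum_iN_i$, and let $e_{ij}$ be the number of arcs from label $i$ to label $j$.

### Insertion identities

Define
$$a_v^i(\sigma)=\mathbf 1[\sigma_v=\ast]\;\lambda_v^i\prod_{\substack{u:\,v\to u\\ \sigma_u\ne\ast}}w_{i\sigma_u}\prod_{\substack{u:\,u\to v\\ \sigma_u\ne\ast}}w_{\sigma_ui},\qquad A_i=\sum_va_v^i,\qquad M_{ij}=\sum_{u\to v}a_u^ia_v^j.$$
If $v$ is empty, giving it label $i$ produces a configuration $\sigma^{v,i}$ of weight $a_v^i(\sigma)\pi(\sigma)$. Hence, under the Gibbs measure, every function $f$ satisfies
$$\mathbb E\big[\mathbf 1[\sigma_v=i]f(\sigma)\big]=\mathbb E\big[a_v^i(\sigma)f(\sigma^{v,i})\big].\tag{1}$$
This is the discrete Georgii–Nguyen–Zessin identity. Since $D$ has no 2-cycles, applying it twice gives
$$\mathbb P(\sigma_u=i,\ \sigma_v=j)=w_{ij}\,\mathbb E[a_u^ia_v^j]\qquad\text{for each arc }u\to v.\tag{2}$$
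In particular $\mathbb EN_i=\mathbb EA_i$ and $\mathbb Ee_{ij}=w_{ij}\mathbb EM_{ij}$. Identities (1) and (2) remain true after conditioning on the states of any vertices other than those being inserted.

### Free energy

For a distribution $\mu$ on configurations, with Shannon entropy $\operatorname{Ent}(\mu)$, let
$$F(\mu)=\operatorname{Ent}(\mu)+\mathbb E_\mu\log\pi=\log Z-\operatorname{KL}(\mu\,\|\,\pi/Z).$$
Thus $F(\mu)\le\log Z$, with equality for the Gibbs measure.

Suppose each vertex $v$ has just one available label, of activity $\lambda_v$, and all weights equal $e^{-\beta}$. If $\mu$ labels the vertices independently with probabilities $p_v$, then
$$\log Z\ge F(\mu)\ge\sum_vp_v\log\frac{\lambda_v}{p_v}-\beta\sum_{u\to v}p_up_v.\tag{3}$$
Terms with $p_v=0$ are zero.

### Splitting

Suppose all diagonal weights $w_{ii}$ equal $w>0$. To *split* the model, replace each label $i$ by two children $i0$ and $i1$, each with half the activity of $i$. Children of distinct labels inherit the weights of their parents. For siblings, set
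$$w_{i0,i1}=1,\qquad w_{i0,i0}=w_{i1,i1}=w_{i1,i0}=w^{4/3}.$$
To split a distribution $\mu$, let every labelled vertex independently choose a uniformly random child of its label.

**Lemma 4.** Splitting both the model and $\mu$ preserves $F(\mu)$. In particular, splitting does not decrease $Z$.

*Proof.* The entropy rises by $\mathbb EN\log2$, and the contribution of the activities falls by the same amount. An arc whose ends had equal labels now contributes $\frac34\log w^{4/3}=\log w$ in expectation. Other arcs contribute as before. For the last statement, take $\mu$ to be the Gibbs measure. ∎

## 3. Large acyclic sets

The following inequality is the key step. It uses the variance of what are called innovations in spatial statistics (compare [2]).

**Lemma 5.** Let $i\ne j$ be labels with $w_{ii}=w_{jj}=x$, $w_{ij}=1$ and $w_{ji}=y$. Under the Gibbs measure,
$$(1-y)\,\mathbb EM_{ji}\le\mathbb E[N_i+N_j]+(1-x)\,\mathbb E[M_{ii}+M_{jj}].$$

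*Proof.* Put $R_v^k=\mathbf 1[\sigma_v=k]-a_v^k$. By (1),
$$\mathbb E[R_v^kf]=\mathbb E\big[a_v^k\,(f(\sigma^{v,k})-f(\sigma))\big].$$
Taking $f=R_u^l$ gives
$$\mathbb E[R_v^kR_u^l]=\begin{cases}\mathbf 1[k=l]\,\mathbb Ea_v^k+\mathbb E[a_v^ka_v^l]&\text{if }u=v,\\ (1-w_{kl})\,\mathbb E[a_v^ka_u^l]&\text{if }v\to u,\\ (1-w_{lk})\,\mathbb E[a_v^ka_u^l]&\text{if }u\to v,\\ 0&\text{otherwise.}\end{cases}$$
Therefore
$$0\le\mathbb E\Big(\sum_v(R_v^i-R_v^j)\Big)^2=\mathbb E\Big[A_i+A_j+\sum_v(a_v^i-a_v^j)^2+2(1-x)(M_{ii}+M_{jj})-2(1-y)M_{ji}\Big].$$
Now use $(a_v^i-a_v^j)^2\le a_v^i+a_v^j$ and $\mathbb EA_k=\mathbb EN_k$, and divide by 2. ∎

Let $Z_k(\Lambda,w)$ be the value of $Z$ in the following model. The labels are the binary strings of length $k$, ordered lexicographically. All activities equal $\Lambda/2^k$. The weight $w_{ij}$ is $1$ if $i<j$, is $w$ if $i=j$, and is $0$ if $i>j$.

**Lemma 6.** If $0<w<1/8$, $z=w^{4/3}$ and $0<\Lambda\le1-z$, then
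$$Z_k(\Lambda,w)\le Z_{k+1}\Big(\frac{\Lambda}{1-z},\,2z\Big).$$

*Proof.* Split the model. By Lemma 4, $Z$ does not decrease. Then, for $0\le t\le t_*=-\log(1-z)$, multiply all activities by $e^t$, and for every parent label $i$ set
$$w_{i0,i0}=w_{i1,i1}=x(t)=1-(1-z)e^{-t},\qquad w_{i1,i0}=y(t)=1-(1-z)e^{t}.$$
At $t=0$ this is the split model. We have $x'=1-x$ and $y'=-(1-y)$. By (2), for $t<t_*$,
$$\frac{d}{dt}\log Z=\sum_i\mathbb E\Big[N_{i0}+N_{i1}+(1-x)(M_{i0,i0}+M_{i1,i1})-(1-y)M_{i1,i0}\Big].$$
Every summand is nonnegative by Lemma 5. At $t_*$ we have $y=0$ and $x=1-(1-z)^2\le2z$. Raising $x$ to $2z$ does not decrease $Z$. ∎

**Proposition 7.** For every $w\in(0,1/8)$ there is $c>0$ such that every oriented graph has at least $\sum_{S\subseteq V}c^{|S|}w^{e(S)}$ acyclic sets.

*Proof.* Let $w_0=w$ and $w_{k+1}=2w_k^{4/3}$. Then $8w_k=(8w)^{(4/3)^k}$, so $w_k\to0$ and $c=\prod_{k\ge1}(1-w_k/2)$ is positive. By Lemma 6, for every $k$,
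$$\sum_Sc^{|S|}w^{e(S)}=Z_0(c,w)\le Z_k(1,w_k).$$
The configurations with a given set $S$ of labelled vertices contribute at most $1$ to $Z_k(1,w_k)$. If $S$ contains a directed cycle, they contribute at most $w_k$, because labels cannot increase along every arc of the cycle. Let $k\to\infty$. ∎

**Proof of Theorem 1.** Fix $\beta>\log8$, and take $c$ from Proposition 7 with $w=e^{-\beta}$. Let $T$ be the number of acyclic sets and $\alpha$ their maximum size. Inequality (3) with $p_v=p=\log d/(\beta d)$ gives
$$\log T\ge np\Big(\log\frac cp-\frac{\beta pd}2\Big)=\Big(\frac12-o(1)\Big)np\log d.$$
On the other hand, $T\le d^{\alpha}\sum_{S\subseteq V}d^{-|S|}\le d^\alpha e^{n/d}$. Hence
$$\alpha\ge(1-o(1))\frac{n\log d}{2\beta d}.$$
Let $\beta$ decrease to $3\log2$. ∎

## 4. Fractional colouring and colouring almost all vertices

### Replicas

For $h:V\to\mathbb Z_{\ge0}$, define an oriented graph $D_h$ as follows. Its vertices are the pairs $(v,s)$, where $s$ is a binary string of length $h(v)$. There is an arc $(u,s)\to(v,s')$ when $u\to v$ in $D$ and one of $s,s'$ is a prefix of the other. If $D$ has maximum degree at most $\Delta$, the number of arcs of $D_h$ is
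$$\sum_{u\to v}2^{\max\{h(u),h(v)\}}\le\Delta\sum_v2^{h(v)}=\Delta\,|V(D_h)|.\tag{4}$$
For an infinite binary string $\omega$, the vertices $(v,s)$ with $s$ a prefix of $\omega$ induce a copy of $D$. We call it the *branch* $\omega$. Adding a fixed infinite string coordinatewise modulo 2 is an automorphism of $D_h$. These automorphisms act transitively on the copies of each vertex.

**Proof of Theorem 2(a).** We may assume that $\Delta$ is large. By linear programming duality, it suffices to find, for any positive vertex weights, an acyclic set carrying an $\Omega(\log\Delta/\Delta)$ fraction of the total weight. After scaling, and losing a factor of 2, we may assume the weights are $2^{h(v)}$ with $h(v)\in\mathbb Z_{\ge0}$.

By (4) and Theorem 1, $D_h$ has an acyclic set $I$ of size $\Omega(\log\Delta/\Delta)\sum_v2^{h(v)}$. Its intersection with a uniformly random branch is an acyclic set of $D$ with expected weight exactly $|I|$. ∎

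### Halving the degree

**Lemma 8.** Let $D$ have maximum degree at most $\Delta$, and let $d\ge\log_2\Delta$ and $8/\Delta\le p\le1$. Let $I\subseteq S$ be random vertex sets. Suppose that $S$ contains the vertices independently, each with probability at most $d/\Delta$, and that $\mathbb P(v\in I)\ge p$ for every $v$.

Take $q=\lceil4/p\rceil$ independent copies $I_1,\dots,I_q$ of $I$. For each vertex $u$, the probability that more than $\Delta/2$ neighbours of $u$ lie outside $\bigcup_cI_c$ is at most $\exp(-\Delta/(288d^2))$.

*Proof.* Chernoff's inequality gives $\mathbb P(|S\cap N(u)|>6d)\le2^{-6d}\le p/2$. Let $B_c=I_c\cap N(u)$ if this set has size at most $6d$, and let $B_c=\varnothing$ otherwise. Each neighbour of $u$ lies in $B_c$ with probability at least $p/2$.

Thus $Y=|N(u)\setminus\bigcup_cB_c|$ has mean at most $e^{-2}\Delta<\Delta/4$. Changing one $B_c$ changes $Y$ by at most $6d$, and $q\le\Delta$. McDiarmid's inequality gives
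$$\mathbb P(Y>\Delta/2)\le\exp\Big(-\frac{2(\Delta/4)^2}{36qd^2}\Big)\le\exp\Big(-\frac{\Delta}{288d^2}\Big).\qquad∎$$

**Proof of Theorem 2(b).** We may assume that $\Delta$ is large in terms of $\varepsilon$. We work in rounds, with $\Delta'=\Delta,\Delta/2,\Delta/4,\dots$, for as long as $\Delta'\ge\Delta/\log\Delta$. At the start of a round the remaining graph has maximum degree at most $\Delta'$.

Put $d=(\Delta')^{\varepsilon/3}$, and let $S$ contain each remaining vertex independently with probability $d/(2\Delta')$. Let $S'$ consist of the vertices of $S$ with at most $d$ neighbours in $S$. By Markov's inequality, $\mathbb P(v\in S')\ge d/(4\Delta')$. Applying part (a) to $D[S']$ gives a random acyclic set $I\subseteq S$ that contains each vertex with probability $\Omega(\log d/\Delta')$.

Colour and remove the $O_\varepsilon(\Delta'/\log\Delta)$ sets given by Lemma 8. Move to $X$ all remaining vertices that still have degree above $\Delta'/2$. For some outcome, at most $n\exp(-(\Delta')^{1-2\varepsilon/3}/288)$ vertices are moved.

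There are $O(\log\log\Delta)$ rounds, so $|X|\le n\exp(-\Delta^{1-\varepsilon})$. The rounds use $O_\varepsilon(\Delta/\log\Delta)$ colours in total. The final graph has maximum degree below $\Delta/\log\Delta$ and is coloured greedily.

For the last assertion, repeat the procedure on $D[X]$. Nothing remains after $\lfloor\log n/\Delta^{1-\varepsilon}\rfloor+1$ applications. ∎

## 5. A local construction

To handle $\Delta_{\min}$ we need a slightly more general setting. An *$m$-typed* oriented graph has its vertices partitioned into at most $m$ types. A set is *good* if it is acyclic and contains no arc between different types.

An *$r$-local rule* gives the vertices independent random seeds and outputs a vertex set. Whether $v$ is output must be determined by the typed graph and the seeds within distance $r$ of $v$. The rule may use a fixed ordering of the vertices, but the law of its output must be invariant under isomorphisms of typed oriented graphs.

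Throughout this section $d$ is a sufficiently large integer, $L=\log d$, and $D$ has $n$ vertices and maximum degree at most $d$.

**Proposition 9.** For $m\le L^2$ there is a $d^{15}$-local rule which, on every such $m$-typed $D$, outputs a good set of expected size at least $\rho n$, where
$$\rho=\frac{L}{100\,d\log L}.$$

We replace the Gibbs measure by a Markov chain that resamples neighbourhoods. The chain need not mix. We use only that it gains free energy whenever it is far from local equilibrium. This principle is taken from the locally stationary distributions of Liu, Mohanty, Raghavendra, Rajaraman and Wu [9]; see also [11].

All weights in this section lie in $[d^{-2},1]$. Let $P_v$ be the Markov operator that resamples the closed neighbourhood $N[v]$ from the Gibbs measure, conditional on everything else. Thus $P_vf$ is a conditional Gibbs expectation of $f$. For a distribution $\mu$, put
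$$\eta_v=\|\mu-\mu P_v\|_1,\qquad\eta=\sum_v\eta_v.$$
Then
$$|\mathbb E_\mu f-\mathbb E_\mu P_vf|\le\|f\|_\infty\,\eta_v.\tag{5}$$
The chain rule for relative entropy, Pinsker's inequality and Cauchy–Schwarz give
$$\sum_v\big(F(\mu P_v)-F(\mu)\big)=\sum_v\operatorname{KL}(\mu\,\|\,\mu P_v)\ge\frac12\sum_v\eta_v^2\ge\frac{\eta^2}{2n}.\tag{6}$$

### A local substitute for Lemma 5

The first step of the next proof is in the spirit of Shearer's neighbourhood argument [10].

**Lemma 10.** Let $i\ne j$ be labels with $w_{ij}\le1/2$ and $w_{ii}=w_{jj}=x$. Every distribution $\mu$ satisfies
$$\frac{\mathbb E_\mu e_{ij}}{w_{ij}}\le192L^2\,\mathbb E_\mu\Big[N_i+N_j+\frac{e_{ii}+e_{jj}}x\Big]+\frac{2n}{d^2}+d^4\eta.$$

*Proof.* **Step 1: neighbourhood partition functions.** Define
$$Q_v^+=\sum_{J\subseteq N^+(v)}x^{e(J)}\prod_{u\in J}\frac{a_u^j}2,\qquad Q_v^-=\sum_{J\subseteq N^-(v)}x^{e(J)}\prod_{u\in J}\frac{a_u^i}2.$$
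Let $B=B(\sigma)$ be the set of out-neighbours of $v$ with label $j$, and let $\sigma\setminus J$ denote $\sigma$ with $J$ emptied. Inserting the vertices of $J$ one at a time with (1) gives
$$P_v(a_v^iQ_v^+)=P_v\Big(\sum_{J\subseteq B}2^{-|J|}a_v^i(\sigma\setminus J)\Big).$$
Since $a_v^i(\sigma\setminus J)\le w_{ij}^{|B|-|J|}$, the inner sum is at most $(\frac12+w_{ij})^{|B|}\le1$. So $P_v(a_v^iQ_v^+)\le1$, and symmetrically $P_v(a_v^jQ_v^-)\le1$. It follows that
$$\phi_v=d\,\big(a_v^i\,\mathbf 1[Q_v^+>d^3]+a_v^j\,\mathbf 1[Q_v^->d^3]\big)$$
satisfies $0\le\phi_v\le d$ and $P_v\phi_v\le2/d^2$.

**Step 2: a pointwise bound.** Fix $\sigma$, and write $\theta_v^k=\sum_{u\in N(v)}a_u^k$. Note that $\sum_va_v^k\theta_v^k=2M_{kk}$. For a vertex $v$ put
$$\theta=\theta_v^i,\qquad U=\{u\in N^+(v):\theta_u^j\le\theta\},\qquad Y=\sum_{u\in U}a_u^j.$$
Let $\beta=\log(1/x)\le2L$ and $\kappa=1/(16(1+\beta\theta))$. The quantity $Q_v^+$ is the value of $Z$ for a one-label model on $N^+(v)$. Apply (3) to it, with $p_u=\kappa a_u^j$ on $U$ and $p_u=0$ elsewhere. This gives
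$$\log Q_v^+\ge\kappa Y\log\frac1{2\kappa}-\frac{\beta\kappa^2\theta Y}2\ge\kappa Y\Big(\log8-\frac1{32}\Big)\ge\kappa Y.$$
So if $Q_v^+\le d^3$, then $Y\le3L/\kappa\le96L^2(1+\theta_v^i)$. In every case $Y\le d$. The symmetric statements hold for in-neighbours, with $i$ and $j$ exchanged.

Charge the term $a_v^ia_u^j$ of $M_{ij}$, for an arc $v\to u$, to $v$ if $\theta_u^j\le\theta_v^i$, and to $u$ otherwise. Summing the charges gives
$$M_{ij}\le96L^2\,(A_i+A_j+2M_{ii}+2M_{jj})+\sum_v\phi_v.\tag{7}$$

**Step 3: expectations.** For labels $k,l$, consider the functions
$$\mathbf 1[\sigma_v=k]-a_v^k\qquad\text{and}\qquad\sum_{u\in N^+(v)}\Big(\frac{\mathbf 1[\sigma_v=k,\ \sigma_u=l]}{w_{kl}}-a_v^ka_u^l\Big).$$
By (1) and (2), $P_v$ sends both to zero. Their absolute values are at most $1$ and $d^3$ respectively. Hence (5) gives
$$|\mathbb E_\mu N_k-\mathbb E_\mu A_k|\le\eta,\qquad\Big|\frac{\mathbb E_\mu e_{kl}}{w_{kl}}-\mathbb E_\mu M_{kl}\Big|\le d^3\eta,\qquad\sum_v\mathbb E_\mu\phi_v\le\frac{2n}{d^2}+d\eta.$$
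Substitute these into the expectation of (7). The total coefficient of $\eta$ is at most $d^3+96L^2(2+4d^3)+d\le d^4$. ∎

### A local substitute for Lemma 6

Put $g=L^6$. By *the dynamics* we mean the following process. Each vertex $v$ has a Poisson clock of rate $d^{10}$. When it rings, we apply $P_v$ for the current model, whose parameters may vary with time.

**Lemma 11.** Consider a model with at most $L^5$ labels, and let $d^{-2}\le z\le1/g$. Let $\mathcal P$ be a set of ordered pairs of distinct labels, with each label in at most $2L^2$ pairs. Suppose that all diagonal weights and all weights on $\mathcal P$ equal $z$, and that the total activity at each vertex is at most $e^{-gz}$.

Form a new model by setting the weights on $\mathcal P$ to $d^{-2}$, setting the diagonal weights to $gz$, and multiplying all activities by $e^{gz}$. There is a schedule of duration at most $z$, not depending on $D$ or $\mu$, under which the dynamics takes any distribution $\mu$ of full support to a distribution $\mu'$ with
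$$F_{\rm new}(\mu')\ge F_{\rm old}(\mu)-nd^{-3/2}.$$

*Proof.* For $0\le t\le z-d^{-2}$, let the weights on $\mathcal P$ be $y=z-t$, let the diagonal weights be $x=z+(g-1)t$, and multiply the activities by $e^{(g-1)t}$. Then
$$\partial_t\log\pi=(g-1)\Big(N+\sum_i\frac{e_{ii}}x\Big)-\sum_{(i,j)\in\mathcal P}\frac{e_{ij}}y.$$
Let $\mu_t$ be the law of the process at time $t$. It has full support. Sum Lemma 10 over $\mathcal P$. Since $384L^4\le g-1$ and $|\mathcal P|\le L^7$, we obtain
$$\mathbb E_{\mu_t}\partial_t\log\pi\ge-L^7\Big(\frac{2n}{d^2}+d^4\eta\Big).$$

The law evolves by $\dot\mu_t=d^{10}\sum_v(\mu_tP_v-\mu_t)$. As $F$ is concave, its derivative in the direction $\mu_tP_v-\mu_t$ is at least $F(\mu_tP_v)-F(\mu_t)$. Using (6) and then minimising over $\eta$,
$$\frac{d}{dt}F_t(\mu_t)\ge\frac{d^{10}\eta^2}{2n}-L^7d^4\eta-\frac{2L^7n}{d^2}\ge-\frac{(L^{14}/2+2L^7)\,n}{d^2}\ge-nd^{-3/2}.$$
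The duration is less than 1. Finally raise the diagonal weights to $gz$ and the activity factor to $e^{gz}$. This does not decrease $F$. ∎

### Proof of Proposition 9

**The process.** Put
$$w_k=g^{-3}\exp\big(-(4/3)^k\big),\qquad z_k=w_k/g,$$
so that $z_{k+1}=w_k^{4/3}$. Let $K$ be least with $w_K\le1/d$. Then $K\ge1$ and $(4/3)^{K-1}<L$, which gives $2^K\le L^3$. Also $z_k>d^{-4/3}$ for all $k\le K$.

Start with one label for each type. A vertex has activity $1/2$ for its own type and $0$ for the others, and all weights equal $z_0$. Put $\beta=\log(1/z_0)=24\log L+1$. Label the vertices independently with probability $p=L/(\beta d)$. By (3), the initial free energy is at least
$$np\Big(\log\frac1{2p}-\frac L2\Big)\ge\frac{npL}3.$$

First apply Lemma 11 with $z=z_0$, where $\mathcal P$ consists of all ordered pairs of distinct types. Then, for $k=1,\dots,K$, split the model and the distribution, and apply Lemma 11 with $z=z_k$ and $\mathcal P=\{(i1,i0):i\text{ a parent label}\}$.

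The hypotheses hold throughout. Stage $k$ ends with diagonal weights $w_k$. There are at most $m2^K\le L^5$ labels. The total activity at a vertex never exceeds $\frac12\exp(\sum_kw_k)\le1$. Full support is preserved.

The total running time is at most $\sum_kz_k\le1$. By Lemmas 4 and 11, the final distribution $\mu$ satisfies
$$F(\mu)\ge\frac{npL}3-(K+1)nd^{-3/2}\ge\frac{npL}3-\frac nd.\tag{8}$$

**Extracting a good set.** A final label is a type followed by a binary string of length $K$. An arc between labelled vertices has weight 1 if its ends have the same type and the string strictly increases along it. Otherwise its weight is at most $1/d$, and we call it *violated*. Let $b$ be the number of violated arcs.

Apply $F\le\log Z$ to the model with activities $\lambda_v^i/d$ and all weights 1. This gives
$$\operatorname{Ent}(\mu)+\mathbb E_\mu\sum_{v:\,\sigma_v\ne\ast}\log\lambda_v^{\sigma_v}\le L\,\mathbb E_\mu N+\frac nd.$$
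Hence $F(\mu)\le L\,\mathbb E_\mu[N-b]+n/d$. Together with (8),
$$\mathbb E_\mu[N-b]\ge\frac{np}3-\frac{2n}{dL}.\tag{9}$$

**Locality.** The seed of $v$ contains its initial coin, its splitting coins, its clock, and the randomness for the updates at its rings. An update at $v$ changes states within distance 1 of $v$, and reads states within distance 2.

Put $s=6d^{14}$. Call $u$ *unsafe* if there are rings at vertices $v_1,\dots,v_s$, at strictly decreasing times, with $\operatorname{dist}(u,v_1)\le1$ and $\operatorname{dist}(v_l,v_{l+1})\le3$ for all $l<s$. A ball of radius 3 has at most $d^4$ vertices, so
$$\mathbb P(u\text{ is unsafe})\le\frac{(d^4\cdot d^{10})^s}{s!}\le2^{-s}.$$
Whether $u$ is safe is determined within distance $3s$ of $u$. If $u$ is safe, tracing the updates backwards in time shows that its final state is also determined within distance $3s$.

Output the safe labelled vertices that are not the tail of a violated arc with a safe head. This set spans no violated arc, so it is good. Membership is determined within distance $3s+1\le d^{15}$. The joint law of the clocks and the final configuration is invariant under isomorphisms, and hence so is the law of the output. By (9), its expected size is at least
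$$\frac{np}3-\frac{2n}{dL}-2^{-s}n\ge\frac{np}4\ge\rho n.\qquad∎$$

## 6. Colouring every vertex

Proposition 9 is a statement about the average vertex. We now use replicas and a fixed point to make it hold at every vertex, without losing locality.

**Proposition 12.** Let $\Delta$ be large, let $d=\lfloor\Delta^{1/20}\rfloor$ and $\gamma=d/(4\Delta)$, and let $\rho$ be as in Proposition 9. Let $D$ be an $m$-typed oriented graph of maximum degree at most $\Delta$, with $m\le\log^2d$. There are random sets $I\subseteq S$, generated from independent seeds at the vertices, such that:

1. $I$ is good, and $S$ contains the vertices independently with probability $\gamma$;
2. the event $v\in I$ depends only on the seeds within distance $d^{15}+2$ of $v$;
3. $\mathbb P(v\in I)\ge p:=\rho\gamma/16$ for every $v$.

*Proof.* Let $n=|V|$, and fix an integer $B$ with $2^B>n/p$. For $\xi\in[0,B]^V$, perform the following experiment.

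- Let $h(v)=\lfloor\xi_v+U_v\rfloor$, where the $U_v$ are independent and uniform on $[0,1)$. Form $D_h$, with copies inheriting their types.
- Sample each vertex of $D_h$ independently with probability $\gamma$. Let $H$ be induced by the sampled vertices that have at most $d$ sampled neighbours.
- Run the rule of Proposition 9 on $H$.

Identify $D$ with the all-zero branch. Let $S$ be the set of its sampled vertices, and let $I$ be the set of its output vertices.

Property 1 is immediate. For property 2, let the seed of $v$ consist of $U_v$ together with the sampling coins and rule seeds of all potential copies of $v$, and fix an ordering of all potential copies. The projection $D_h\to D$ sends arcs to arcs, so it does not increase distances. Whether a copy of $v$ belongs to $H$ depends only on the seeds in $N[v]$. Thus properties 1 and 2 hold for every $\xi$.

Let $f_v(\xi)=\mathbb P(v\in I)$. This is continuous in $\xi$, because $h$ ranges over a finite set and its law is continuous in $\xi$.

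Condition on $h$. By (4), the expected number of arcs between sampled vertices is at most $\gamma^2\Delta|V(D_h)|=\gamma d|V(D_h)|/4$. So the expected number of sampled vertices with more than $d$ sampled neighbours is at most $\gamma|V(D_h)|/2$. It follows that the output has expected size at least $\rho\gamma|V(D_h)|/2$. By the symmetry of $D_h$, all copies of a vertex are equally likely to be output. Therefore
$$\sum_v2^{h(v)}\,\mathbb P(v\in I\mid h)\ge\frac{\rho\gamma}2\sum_v2^{h(v)}.$$
Since $|h(v)-\xi_v|\le1$, averaging over $h$ gives
$$\sum_v2^{\xi_v}\big(f_v(\xi)-2p\big)\ge0\qquad\text{for every }\xi.\tag{10}$$

By Brouwer's theorem, the map
$$\xi\longmapsto\Big(\min\big\{B,\ \max\{0,\ \xi_v+p-f_v(\xi)\}\big\}\Big)_{v\in V}$$
has a fixed point $\xi$. At this point, $\xi_v>0$ implies $f_v\le p$, and $\xi_v<B$ implies $f_v\ge p$. If some $\xi_v$ were equal to $B$, the left side of (10) would be at most $n-p2^B<0$. Hence $\xi_v<B$ for all $v$, which proves property 3. ∎

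**Proposition 13.** For large $\Delta$ and $m\le2\log_2\Delta$, every $m$-typed oriented graph of maximum degree at most $\Delta$ can be covered by $O(\Delta\log\log\Delta/\log\Delta)$ good sets.

*Proof.* As before, we use rounds $\Delta'=\Delta,\Delta/2,\dots$ for as long as $\Delta'\ge\Delta/\log\Delta$. In each round, apply Proposition 12 with $\Delta'$ to the remaining graph. Here $d=\lfloor(\Delta')^{1/20}\rfloor$, so $m\le\log^2d$. Take
$$q=\lceil4/p\rceil=O(\Delta'\log\log\Delta/\log\Delta)$$
independent copies of $I$.

By Lemma 8, the event that a given vertex has more than $\Delta'/2$ uncovered neighbours has probability at most $\exp(-(\Delta')^{9/10}/288)$. This event depends only on seeds within distance $d^{15}+3$ of the vertex. It is therefore mutually independent of all but $\exp\big(O((\Delta')^{3/4}\log\Delta')\big)$ of the other such events. By the Local Lemma, some outcome avoids all of them.

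Removing the $q$ good sets leaves maximum degree at most $\Delta'/2$. The numbers of sets used in the rounds are bounded by a geometric series. The final graph is covered by at most $\Delta/\log\Delta+1$ independent sets, and these are good. ∎

**Proof of Theorem 3.** Write $\delta=\Delta_{\min}$. Greedy colouring gives $\vec\chi\le\delta+1$, so we may assume that $\delta$ is large. Every vertex has out-degree at most $\delta$ or in-degree at most $\delta$. By using two palettes, and reversing all arcs in one part, we may assume that all out-degrees are at most $\delta$.

We arrange the vertices in levels, using weights of the kind used by Fan, Lu and Chen [5]. There are numbers $c_v\ge1$ with
$$c_v=1+\frac1{2\delta}\sum_{u:\,u\to v}c_u.$$
Indeed, the linear operator on the right is nonnegative and has $\ell^1$-norm at most $1/2$, so its Neumann series converges. Put $\ell(v)=\lfloor\log_2c_v\rfloor$. Let $D'$ be the spanning subgraph formed by the arcs $u\to v$ with $\ell(u)\ge\ell(v)$.

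Each arc $u\to v$ of $D'$ has $c_u>c_v/2$, while $\sum_{u:\,u\to v}c_u<2\delta c_v$. This has two consequences:

- In-degrees in $D'$ are less than $4\delta$, so $D'$ has maximum degree at most $5\delta$.
- Every arc $u\to v$ of $D'$ satisfies $0\le\ell(u)-\ell(v)<m$, where $m=\lceil\log_2\delta\rceil+2$.

Give $v$ the type $\ell(v)\bmod m$. By the second point, an arc of $D'$ between different levels joins different types. So a good set of $D'$ contains no arc of $D$ from a higher level to a lower one. Any directed cycle of $D$ inside such a set would stay in one level, and would then be a cycle of $D'$, which is impossible.

Thus good sets of $D'$ are acyclic in $D$. Proposition 13 with $\Delta=5\delta$ completes the proof. ∎
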